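\documentclass[preprint,10pt]{elsarticle}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{url}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{frontmatter}

\title{Wild ramification in the Zariski-Riemann space and compactification of Deligne-Mumford stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
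We prove that a separated Deligne-Mumford stack of finite type over a field, or over a Noetherian algebraic space defined over a field, is an open substack of a proper Deligne-Mumford stack. No tameness is assumed. The proof takes place on the Zariski-Riemann space, regarded as the limit of projective models, where we show that wild ramification prescribed at one valuation can be made to die out away from it.
\end{abstract}

\end{frontmatter}

\section{Introduction}

In what follows, $S$ is a Noetherian algebraic space over a field and $\cX$ is a Deligne-Mumford stack, separated and of finite type over $S$. A {\it compactification} of $\cX$ is a Deligne-Mumford stack, proper over $S$, that contains $\cX$ as an open substack. For schemes, the existence of compactifications is a theorem of Nagata \cite{Nag}, whose proof rests on the quasicompactness of Zariski's space of valuation rings \cite{Zar}; later treatments include \cite{Con} and \cite{Tem}. Conrad, Lieblich and Olsson extended the theorem to algebraic spaces \cite{CLO}. Kresch compactified quotient stacks with quasiprojective coarse space in characteristic $0$ \cite{Kre}. By combining Zariski-Riemann spaces with root stacks, Rydh settled characteristic $0$ in general, as well as positive characteristic under a tameness hypothesis \cite{RydTame}. This leaves the wild case, in which the characteristic may divide the orders of the stabilizers. To our knowledge that case has remained open.

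Our purpose is to settle it. We show in Theorem~\ref{main} that {\it every such stack $\cX$ has a compactification}. In particular, Nagata's theorem holds for Deligne-Mumford stacks over every field. What is new is the case of characteristic $p>0$. Bases of mixed characteristic are not treated.

We take our point of view from Olberding \cite{Olb}, who studies the Zariski-Riemann space as a limit of projective models and uses its patch topology to pass between statements about valuations and statements about models. We apply this to ramification. Near a single valuation at infinity, $\cX$ has a finite \'etale cover by a scheme, and normalization compactifies it there. Finitely many such local compactifications suffice, but they do not glue, because their ramification differs on the overlaps. One wants to enlarge the ramification near a given valuation without disturbing what happens far from it. For tame ramification this is done by taking roots of exceptional divisors. For wild ramification we use a polynomial
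$$\Phi(z)-g(z^q)-\epsilon,$$
where $q$ is a power of $p$ and $\Phi$ is a composite of translations and of power maps of degree prime to $p$. Any finite separable extension can be realized at the given valuation by a suitable $g$. Wild inertia cannot permute roots that are very close together, so the branching of the polynomial can be ignored. And wild inertia fixes all the roots as soon as one of the translations is large.

In Section 2 we describe the boundary of the Zariski-Riemann space and show that a cover unramified at every valuation is \'etale over some model. In Section 3 we reduce the compactification problem, for stacks with quasiprojective coarse space, to finding what we call an unramified atlas. Section 4 removes tame ramification from an atlas, following Rydh. Section 5, which contains the main new construction, removes wild ramification. In Section 6 we assemble these results and pass to arbitrary coarse spaces.

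\medskip

{\it Conventions.} Valuations are written multiplicatively and may have any rank; for their theory we refer to \cite{EP}. A finite \'etale scheme over $T$ is {\it split} if it is a disjoint union of open and closed subschemes of $T$. The {\it normalization} of a scheme $B$ in an affine $B$-scheme $T$ is the spectrum of the integral closure of $\OO_B$ in $\OO_T$. It is functorial and commutes with \'etale base change \cite{Stacks}. By the Keel-Mori theorem, $\cX$ has a coarse space, which is separated and of finite type over $S$. The map from $\cX$ to it is proper and quasifinite, and its formation commutes with flat base change. \'Etale locally on the coarse space, $\cX$ is the quotient of an affine scheme by a finite group; see \cite[Theorems 11.1.2 and 11.3.1]{Ols}.

\section{The boundary of the Zariski-Riemann space}

Through the end of Section 5 we fix a Noetherian ring $A$ containing a field, a projective $A$-scheme $\ov Y$ and an effective Cartier divisor $D$ on $\ov Y$. We put $Y=\ov Y\smallsetminus D$, and $\pi$ always denotes a local equation of $D$. For a $\ov Y$-scheme $B$, the preimages of $Y$ and $D$ are the {\it interior} $B^\circ$ and the {\it boundary} $\partial B$.

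A {\it model} is a projective $\ov Y$-scheme $M$ such that $M^\circ\to Y$ is an isomorphism and $\partial M$ is an effective Cartier divisor. The blowup of a model in a subscheme supported on its boundary is a model. Two models are dominated by the schematic closure of $Y$ in their fiber product. The limit $\X$ of the models, as locally ringed spaces, is the {\it Zariski-Riemann space} of the pair $(\ov Y,Y)$.

We call a scheme $B$ {\it admissible} if it is separated and quasicompact and is given with an \'etale map to a model $M_0$. For a model $M$ dominating $M_0$, set $B_M=B\times_{M_0}M$. This does not change the interior, and we make such base changes freely in order to place finitely many admissible schemes over one model. A {\it boundary point} $b$ of $B$ is a point of $\varprojlim_M\partial B_M$ together with a separable closure of its residue field. A {\it neighborhood} of $b$ is an affine scheme $U$, \'etale over some $B_M$, together with a lift of $b$. Write $\OO_b$ for the stalk of $\X$ at the image of $b$. Then
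$$\OO_b^{\sh}=\varinjlim_U\Gamma(U,\OO_U),\qquad \Lambda_b:=\OO_b^{\sh}[1/\pi]=\varinjlim_U\Gamma(U^\circ,\OO_U),$$
where $U$ ranges over the neighborhoods of $b$. Hence finitely presented data over these rings spread out to a neighborhood. The structure of the rings is well known (compare \cite{Fuj,Tem}), and we include the short proof.

\begin{proposition}\label{stalk}
Let $b$ be a boundary point, and let $\pp=\bigcap_n\pi^n\OO_b$.
\begin{itemize}
\item[{\em (1)}] There is $y\in Y$ such that $\OO_b[1/\pi]=\OO_{Y,y}$, with maximal ideal $\pp$. The ring $\OO_b/\pp$ is a valuation ring of $k(y)$ in which every nonzero element divides a power of $\pi$.
\item[{\em (2)}] $\Lambda_b$ is a henselian local ring with maximal ideal $\pp\Lambda_b$. Its residue field $K_b$ is the strict henselization of the valued field $k(y)$.
\item[{\em (3)}] Let $\Lambda'$ be a finite $\Lambda_b$-algebra and $\lambda\in\Lambda'$. Then $\pi^N\lambda$ is integral over $\OO_b^{\sh}$ for some $N$. If $\lambda\in\pp\Lambda'$, then $\pi^{-N}\lambda$ is integral over $\OO_b^{\sh}$ for every $N$.
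\end{itemize}
\end{proposition}

\begin{proof}
(1) A finitely generated ideal of $\OO_b$ containing a power of $\pi$ comes from a coherent ideal on some model that is cosupported on the boundary. Blowing it up shows that the ideal is principal. Since $\OO_b$ is local, an ideal $(f,\pi^n)$ is therefore generated by $f$ or by $\pi^n$. So each $f$ either lies in $\pp$ or divides a power of $\pi$, and not both, because $\pi$ is a nonzerodivisor and a nonunit. Thus $\pp$ is prime, $\pi\pp=\pp$, and $\OO_b[1/\pi]=(\OO_b)_\pp$ has maximal ideal $\pp$. Two elements outside $\pp$ generate a principal ideal, so $\OO_b/\pp$ is a valuation ring. Finally, $\OO_b[1/\pi]$ is local and is a direct limit of localizations of the ring of an affine open subset of $Y$, so it is a local ring of $Y$.

(2) The ring $\OO_b^{\sh}/\pp\OO_b^{\sh}$ is the strict henselization of $\OO_b/\pp$, a valuation ring with the same value group. The ideal $\pp\OO_b^{\sh}$ is uniquely $\pi$-divisible, so it is also an ideal of $\Lambda_b$, with quotient $K_b$. By Gabber's criterion \cite[Tag 09XI]{Stacks}, whether a pair is henselian depends only on its ideal, viewed as a ring without unit. Since $(\OO_b^{\sh},\pp\OO_b^{\sh})$ is henselian, so is $(\Lambda_b,\pp\Lambda_b)$.

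(3) For the first assertion, clear denominators in an integral equation. The second follows from the first and the equality $\pi\pp=\pp$.
\end{proof}

We call $y$ the {\it support} of $b$. The next statement is our form of the passage from the limit to a single model; compare \cite[Lemma 2.8 and Proposition 3.3]{Olb}.

\begin{proposition}\label{compact}
Let $B$ be admissible, and choose a neighborhood $U_b$ of each boundary point $b$ of $B$. Then finitely many of the $U_b$, pulled back to a suitable model $M$, cover $\partial B_M$.
\end{proposition}

\begin{proof}
The $\partial B_M$ are Noetherian spectral spaces. With their patch topologies they form a projective system of compact Hausdorff spaces, so the limit is compact. The images of the $U_b$ define an open cover of the limit, and we take a finite subcover. For large $M$, the points of $\partial B_M$ not covered by these finitely many $U_b$ form a patch closed set. The limit of these compact sets is empty, so one of them is empty.
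\end{proof}

A {\it valued point} of $B$ is a morphism $\Spec R\to B$, where $R$ is a strictly henselian valuation ring, that sends the generic point into $B^\circ$ and the closed point into $\partial B$. We write $K$ for the quotient field of $R$. A valued point lifts uniquely to every $B_M$. It then lifts to any \'etale $B_M$-scheme whose image contains its closed point, and hence to one of the finitely many neighborhoods in Proposition~\ref{compact}. Each boundary point $b$ determines a valued point with $K=K_b$. If $T$ is a $B^\circ$-scheme, a {\it valued point of $T$} is a valued point of $B$ together with a lift $\Spec K\to T$.

The elements $\sigma\in\Gal(K^{\sep}/K)$ such that
\begin{equation}\label{wild}
|\sigma a-a|<|a|\quad\text{for all }0\neq a\in K^{\sep}
\end{equation}
form the wild inertia group. Its fixed field $K^t$ is generated by the $n$th roots of the elements of $K$, with $n$ invertible in $K$. We say that $K$, or the valued point, is {\it tamely closed} if $K=K^t$. Algebraic extensions of tamely closed fields are tamely closed. In characteristic $0$, tamely closed means algebraically closed.

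By a {\it cover over $B$} we mean a finite \'etale morphism $E\to T$, where $T$ is finite over $B^\circ$. It is {\it unramified} if its pullback to every valued point of $T$ is split. It is {\it tame} if this holds at every tamely closed valued point of $T$. (For valuative notions of tameness, see \cite{KS}.)

\begin{lemma}\label{spread}
Let $E\to T$ be a cover over $B$, let $U$ be a neighborhood of a boundary point $b$ of $B$, and let $C$ be finite over $U^\circ$. Put $T_C=T\times_{B^\circ}C$. If $E$ splits over the residue field of each closed point of $T_C\times_{U^\circ}\Spec\Lambda_b$, then $E$ splits over $T_C$ after $U$ is replaced by a smaller neighborhood.
\end{lemma}

\begin{proof}
A finite scheme over the henselian local ring $\Lambda_b$ is a disjoint union of henselian local schemes. So $E$ splits over $T_C\times_{U^\circ}\Spec\Lambda_b$, and the splitting spreads out.
\end{proof}

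\begin{proposition}\label{etale}
Let $E\to T$ be an unramified cover over $B$. Then there is a model $M$ such that the normalization of $B_M$ in $E$ is finite and \'etale over the normalization of $B_M$ in $T$.
\end{proposition}

\begin{proof}
Let $b$ be a boundary point of $B$. The residue field of a closed point of $T\times_{B^\circ}\Spec\Lambda_b$ is finite over $K_b$. It is therefore strictly henselian and gives a valued point of $T$, at which $E$ splits. By Lemma~\ref{spread} with $C=U^\circ$, the cover splits over a neighborhood of $b$. By Proposition~\ref{compact}, there is a model $M$ such that $E\to T$ splits \'etale locally on $B_M$ along $\partial B_M$. Normalization commutes with \'etale base change and preserves decompositions into open and closed subschemes. So the map of normalizations also splits \'etale locally along $\partial B_M$. Over the interior it is the map $E\to T$.
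\end{proof}

\section{Atlases over a model}

In this section the coarse space of $\cX$ is $Y$. The case $\cX=Y$ is included. An {\it atlas} of $\cX$ is a pair $(U,Z)$, where $U$ is an admissible scheme that is surjective over a model $M$, and $Z$ is a scheme with a finite \'etale surjection $Z\to\cX\times_YU^\circ$. Being proper and quasifinite over $U^\circ$, the scheme $Z$ is finite over $U^\circ$. The {\it transition cover} of the atlas is the finite \'etale surjection
$$Z\times_{\cX}Z\longrightarrow Z\times_YU^\circ,$$
regarded as a cover over $U\times_MU$. The atlas is {\it unramified} or {\it tame} if its transition cover is.

\begin{lemma}\label{exists}
The stack $\cX$ has an atlas.
\end{lemma}

\begin{proof}
Choose an affine \'etale surjection $Y'\to Y$ such that $\cX\times_YY'$ has a finite \'etale cover by a scheme $Z'$. Let $b$ be a boundary point of $\ov Y$. Since $\Lambda_b$ is henselian, $Y'\times_Y\Spec\Lambda_b$ has an open subscheme that is finite, \'etale and surjective over $\Lambda_b$.  This spreads out to a finite \'etale surjection $Y''\to U_b^\circ$ with a map $Y''\to Y'$, for some neighborhood $U_b$ of $b$. Then $Z'\times_{Y'}Y''$ is a finite \'etale cover of $\cX\times_YU_b^\circ$. By Proposition~\ref{compact}, the disjoint union of $Y'$ and finitely many $U_b$ surjects onto a model.
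\end{proof}

Let $(V,W)$ be an atlas of $Y$ over $M$. A valued point $x$ of $M$ {\it lifts to} $(V,W)$ if there is a valued point of $W$ over it. Unwinding the definitions gives the following criterion.
\begin{quote}
$(*)$ The atlas $(V,W)$ is unramified (resp.\ tame) if and only if, for each valued point (resp.\ tamely closed valued point) $x$ that lifts to $(V,W)$, the cover $W\to V^\circ$ splits at every lift of $x$ to $V$.
\end{quote}
We say that $(V,W)$ {\it splits} a cover $E\to T$ if $E$ is split at every valued point of $T$ whose image in $M$ lifts to $(V,W)$. It {\it tamely splits} the cover if this holds for the tamely closed valued points. It does either of these {\it near} a boundary point $b$ if the condition holds for the valued points that lift to some fixed neighborhood of $b$.

The {\it product} of an atlas $(U,Z)$ of $\cX$ and an atlas $(V,W)$ of $Y$ is the atlas $(U\times_MV,\,Z\times_YW)$ of $\cX$.

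\begin{lemma}\label{product}
The following statements hold. They remain true when ``unramified'' and ``splits'' are replaced by ``tame'' and ``tamely splits.''
\begin{itemize}
\item[{\em (1)}] If $(V,W)$ is an unramified atlas of $Y$ that splits the transition cover of $(U,Z)$, then the product of the two atlases is unramified.
\item[{\em (2)}] Let $E\to T$ be a cover over $B$. Suppose that for each boundary point $b$ of $B$, some unramified atlas of $Y$ splits the cover near $b$. Then some unramified atlas of $Y$ splits the cover.
\end{itemize}
\end{lemma}

\begin{proof}
The transition cover of a product is the fiber product of the pullbacks of the two transition covers. A valued point of its base lifts to $(V,W)$, so in (1) both factors split there. For the same reason, a product of unramified atlases of $Y$ is unramified. A valued point that lifts to a product lifts to each factor. So (2) follows by taking the product of the finitely many atlases selected by Proposition~\ref{compact}. The tame versions are proved by restricting to tamely closed valued points.
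\end{proof}

The next proof uses the following case of Rydh's approximation theorem \cite[Theorem D]{RydApprox}: {\it a quasicompact separated Deligne-Mumford stack over a Noetherian scheme $M$ admits an affine $M$-morphism to a separated Deligne-Mumford stack of finite type over $M$.} It is needed only because normalizations may fail to be finite.

\begin{theorem}\label{glue}
If $\cX$ has an unramified atlas, then there are a model $M$ and a Deligne-Mumford stack $\ov\cX$, proper and quasifinite over $M$, such that $\ov\cX\times_MY=\cX$.
\end{theorem}

\begin{proof}
Let $(U,Z)$ be an unramified atlas over $M$. In this proof, unmarked products are taken over $M$. Put $R=Z\times_\cX Z$, so that $\cX=[Z/R]$. Let $\ov Z$ be the normalization of $U$ in $Z$, and let $\ov R$ be the normalization of $U\times U$ in $R$. Their interiors are $Z$ and $R$, and are schematically dense. The normalization of $U\times U$ in $Z\times_YU^\circ$ is $\ov Z\times U$. By Proposition~\ref{etale}, we may enlarge $M$ so that $\ov R\to\ov Z\times U$ is finite and \'etale. This map is surjective, since its image is closed and contains the interior. By symmetry, both projections $\ov R\to\ov Z$ are \'etale.

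The scheme $\ov R\times_{\ov Z}\ov R$ is finite and \'etale over $U\times\ov Z\times U$. It is therefore the normalization of $U\times U\times U$ in $R\times_ZR$. By functoriality of normalization, the composition, identity and inverse of the groupoid $R\rightrightarrows Z$ extend to $\ov R\rightrightarrows\ov Z$. The groupoid axioms are equalities of maps into separated schemes that hold on schematically dense open subsets, so they hold everywhere. Thus $\widetilde\cX=[\ov Z/\ov R]$ is a quasicompact Deligne-Mumford stack over $M$ with interior $\cX$.

The map $\ov R\to\ov Z\times\ov Z$ is integral, since $\ov R$ is integral over $U\times U$. It is locally of finite type, since $\ov R$ is \'etale over $\ov Z$. So it is finite, and $\widetilde\cX$ is separated. The map $\ov Z\to\widetilde\cX\times U$ is surjective, because its pullback to $\ov Z\times U$ is $\ov R\to\ov Z\times U$. As $\ov Z\to U$ is integral, $\widetilde\cX\to M$ is universally closed.

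Choose an affine $M$-morphism $\widetilde\cX\to\cX_0$, with $\cX_0$ a separated Deligne-Mumford stack of finite type over $M$. This morphism is universally closed, hence integral. So $\widetilde\cX$ is the spectrum of a quasicoherent algebra $\mathcal A$ on $\cX_0$ that is the directed union of its coherent subalgebras \cite[Proposition 15.4]{LMB}. Over $Y$ the algebra $\mathcal A$ is coherent, because $\cX$ is of finite type. Let $\ov\cX$ be the spectrum of a coherent subalgebra that equals $\mathcal A$ over $Y$. Then $\ov\cX$ is separated and of finite type over $M$, with interior $\cX$. The map $\widetilde\cX\to\ov\cX$ is surjective by lying over, so $\ov\cX$ is proper over $M$. Each of its points comes from a point of $\ov Z$, whose residue field is algebraic over that of its image in $M$. Hence $\ov\cX\to M$ is quasifinite.
\end{proof}

\section{Tame covers}

The result of this section is a version for atlases of Rydh's method of combining blowups with roots of exceptional divisors \cite{RydTame}. We give a direct proof.

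\begin{proposition}\label{kummer}
Every tame cover is split by some unramified atlas of $Y$.
\end{proposition}

\begin{proof}
Let $E\to T$ be a tame cover over $B$. By Lemma~\ref{product}(2) it suffices to work near a boundary point $b$ of $B$. Let $K'$ be the residue field of one of the finitely many closed points of $T\times_{B^\circ}\Spec\Lambda_b$. The compositum $K'K_b^t$ is tamely closed, so $E$ splits over it. Hence there are an integer $n$, invertible in $A$, and elements $f_1,\ldots,f_s\in K_b^\times$ such that $E$ splits over $K'(f_1^{1/n},\ldots,f_s^{1/n})$ for each such $K'$.

Elements of $K_b$ of absolute value $1$ are $n$th powers. By Proposition~\ref{stalk} we may therefore assume that the $f_i$ are images of elements of $\OO_b$, again denoted $f_i$, that divide a power of $\pi$. By Lemma~\ref{spread}, there is a neighborhood $U$ of $b$ such that $E$ splits over $T\times_{B^\circ}C$, where $C\to U^\circ$ is defined by the equations $z_i^n=f_i$.

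Each $f_i$ is defined on an open subset of a model. Extend the ideal $(f_i)$ to a coherent ideal cosupported on the boundary, and blow it up. We obtain a model $M$ with effective Cartier divisors $\Delta_1,\ldots,\Delta_s$, supported on $\partial M$, such that $f_i$ is an equation of $\Delta_i$ near $b$. Shrink $U$ so that this holds on $U$. Let $V$ be the disjoint union of finitely many affine open subsets covering $M$ on which the $\Delta_i$ have equations $h_i$. Define $W\to V^\circ$ by the equations $z_i^n=h_i$.

At a valued point $x$ of $M$, two local equations of $\Delta_i$ differ by a unit of a strictly henselian ring, and hence by an $n$th power. Also $K$ contains the $n$th roots of unity. So $x$ lifts to $(V,W)$ precisely when local equations of all the $\Delta_i$ are $n$th powers in $K$, and in that case $W$ splits at every lift of $x$. By $(*)$, the atlas is unramified. A valued point of $T$ that lifts to $U$ and to $(V,W)$ lifts to $T\times_{B^\circ}C$, so $E$ splits there.
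\end{proof}

\section{Wild covers}

We now show that every cover is tamely split by a tame atlas. There is nothing to prove in characteristic $0$, so in this section $A$ has characteristic $p>0$. We begin with an estimate in a single valued field.

Fix a prime $\ell\neq p$. Let $r,n,m$ be positive integers and let $q$ be a power of $p$ such that, with $d=\ell^r$,
\begin{equation}\label{numbers}
q>d,\qquad p\nmid m,\qquad md>qn.
\end{equation}
Given $c_1,\ldots,c_r,g_1,\ldots,g_n,\epsilon$ in a ring of characteristic $p$, define
$$\psi_j(z)=(z+c_j)^\ell-c_j^\ell,\qquad \Phi(z)=(\psi_r\circ\cdots\circ\psi_1)(z^m),\qquad G(z)=\epsilon+\sum_{i=1}^ng_iz^{qi},$$
and let
\begin{equation}\label{poly}
F=\Phi-G.
\end{equation}
Then $F$ is monic of degree $md$, and $F(0)=-\epsilon$. Put $\nu=md+qn+1$.

\begin{lemma}\label{estimate}
Suppose that the $c_j$, the $g_i$ and $\epsilon\neq0$ lie in a field $K$.
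\begin{itemize}
\item[{\em (1)}] The roots of $F$ are nonzero and separable over $K$.
\item[{\em (2)}] Suppose that $K$ is a tamely closed valued field, and that $\tau\geq1$ satisfies $|\epsilon|\geq\tau^{-1}$ and $|g_i|\leq\tau$ for all $i$. If $a$ is a root of $F$ and $\sigma\in\Gal(K^{\sep}/K)$ does not fix $a$, then
$$1>\frac{|\sigma a-a|}{|a|}\geq\tau^{-\nu}\max(1,|c_1|,\ldots,|c_r|).$$
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $a$ be a root. Then $a\neq0$, so $z^m$ is unramified at $a$. Each $\psi_j$ has local degree $1$ or $\ell$ at every point. Thus $\Phi-\Phi(a)$ vanishes at $a$ to an order dividing $d$. On the other hand, $G-G(a)$ vanishes at $a$ to order at least $q>d$. So the multiplicity of $a$ as a root of $F$ divides $d$. It is therefore prime to $p$, and $a$ is separable.

(2) Write $\delta(x)=|\sigma x-x|$ and $\eta=\delta(a)/|a|$. By \eqref{wild}, $0<\eta<1$. If $x\neq0$, then $\sigma x=x(1+u)$ with $|u|<1$. Hence
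\begin{equation}\label{power}
\delta(x^i)\leq\delta(x)|x|^{i-1}\quad\text{for }i\geq1,\text{ with equality if }p\nmid i.
\end{equation}
Define
$$x_0=a^m,\quad x_j=\psi_j(x_{j-1}),\qquad \rho_0=|a|^m,\quad\rho_j=\rho_{j-1}\max(\rho_{j-1},|c_j|)^{\ell-1}.$$
Expanding $\psi_j$ shows by induction that $|x_j|\leq\rho_j$. We claim that
$$\delta(x_j)\geq\eta^{\ell^j}\rho_j.$$
For $j=0$ this follows from \eqref{power}. Assume it for $j-1$. Then $x_{j-1}+c_j$ is not fixed by $\sigma$, so it is nonzero, and \eqref{power} gives
$$\delta(x_j)=\delta(x_{j-1})\,|x_{j-1}+c_j|^{\ell-1}.$$
If $|c_j|>\rho_{j-1}$, then $|x_{j-1}+c_j|=|c_j|$, so $\delta(x_j)/\rho_j=\delta(x_{j-1})/\rho_{j-1}$. If $|c_j|\leq\rho_{j-1}$, then $\rho_j=\rho_{j-1}^\ell$, while $\delta(x_j)\geq\delta(x_{j-1})^\ell$ by \eqref{wild}. The claim follows in both cases.

Set $\mu=\tau\max(|a|^q,|a|^{qn})$. Since $q$ is a power of $p$,
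$$\delta(G(a))\leq\max_i|g_i|\,\delta(a^i)^q\leq\eta^q\mu.$$
Now $G(a)=\Phi(a)=x_r$, so $\eta^d\rho_r\leq\eta^q\mu$. As $q>d$, we obtain
\begin{equation}\label{key}
\rho_r\leq\eta\mu<\mu.
\end{equation}

Next we bound $|a|$. If $|a|\geq1$, then $|a|^{md}\leq\rho_r<\tau|a|^{qn}$, so $|a|<\tau$ by \eqref{numbers}. If $|a|<1$, then $|G(a)|\leq\rho_r<\mu$ and $|G(a)-\epsilon|\leq\mu$. Thus $\tau^{-1}\leq|\epsilon|\leq\tau|a|^q\leq\tau|a|^2$. In both cases $\tau^{-1}\leq|a|\leq\tau$, and so $\mu\leq\tau^{1+qn}$.

Finally, $\rho_0\geq\tau^{-m}$ and $\rho_j\geq\rho_{j-1}^\ell$, so $\rho_j\geq\tau^{-m\ell^j}$ for all $j$. If $|c_j|\geq1$, then $\rho_j\geq\rho_{j-1}|c_j|\geq\tau^{-m\ell^j}|c_j|$, and hence $\rho_r\geq\rho_j^{\ell^{r-j}}\geq\tau^{-md}|c_j|$. Therefore
$$\rho_r\geq\tau^{-md}\max(1,|c_1|,\ldots,|c_r|),$$
and (2) follows from $\eta\geq\rho_r/\mu$.
\end{proof}

The parameters $c_j$ will be functions that are small at a given boundary point, while at least one of them is large at each point on the edge of a region around it. The next lemma, which uses the projectivity of $\ov Y$, supplies them.

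\begin{lemma}\label{region}
Let $b$ be a boundary point of $\ov Y$. There exist a model that is the union of two open subsets $O_1$ and $O_2$, with $b$ lying over $O_1$ and $Y\subseteq O_2$; an affine open subset $\Spec C$ of $Y$ containing $O_1^\circ$; and elements $t\in C^\times$ and $u_1,\ldots,u_r\in C$, such that the following hold.
\begin{itemize}
\item[{\em (1)}] At every valued point of $O_1$, $|\pi|^2\leq|t|$ and $|t|^2\leq|\pi|$.
\item[{\em (2)}] For each $f\in C$ there is $\kappa$ such that $|f|\leq|t|^{-\kappa}$ at every valued point of $O_1$.
\item[{\em (3)}] At $b$, $\max_j|u_j|\leq|t|$.
\item[{\em (4)}] At every valued point of $O_1\cap O_2$, $\max_j|u_j|\geq|t|^{-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a globally generated ample line bundle on $\ov Y$ with a section $h$ such that the open set $\ov Y_h$ is affine, contains the image of $b$, and carries an equation $t$ of $D$. Let $s_1,\ldots,s_r$ be sections generating the line bundle, and let $\Spec C=\ov Y_h\cap Y$. For a valued point whose generic point lies in $\Spec C$, let $H$ be the absolute value of $h$ in a local trivialization. Thus $H\leq1$ and $H^{-1}=\max_j|s_j/h|$.

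Cover $\ov Y$ by finitely many affine open subsets on which the line bundle and $D$ are trivial. On each of them, $t/\pi$ is a unit where $h$ is invertible. So there is an integer $e\geq1$ such that, at all valued points as above,
$$|t|\leq|\pi|H^{-e}\quad\text{and}\quad|\pi|\leq|t|H^{-e}.$$
Likewise, for each $f\in C$ there is $e'$ such that $|f|\leq(|\pi|H)^{-e'}$ at all these points.

Blow up the ideal that is locally $(h^{2e},\pi)$. Let $O_1$ and $O_2$ be the open subsets where its pullback is generated by $h^{2e}$ and by $\pi$, respectively. Then $b$ lies over $O_1$ and $Y\subseteq O_2$. On $O_1$ the element $h^{2e}$ divides $\pi$, so $O_1^\circ\subseteq\Spec C$ and $|\pi|\leq H^{2e}$. Hence
$$|t|^2\leq|\pi|^2H^{-2e}\leq|\pi|,\qquad|t|\geq|\pi|H^e\geq|\pi|^2,\qquad|f|\leq|\pi|^{-2e'}\leq|t|^{-4e'}.$$
This proves (1) and (2). Put $u_j=t(s_j/h)^{8e}$, so that $\max_j|u_j|=|t|H^{-8e}$. At $b$ we have $H=1$, which gives (3). On $O_1\cap O_2$ we have $H^{2e}=|\pi|$, so $\max_j|u_j|=|t||\pi|^{-4}\geq|t|^{-1}$ by (1).
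\end{proof}

\begin{proposition}\label{bump}
Let $b$ be a boundary point of $\ov Y$ with support $y$, and let $L$ be a finite Galois extension of $k(y)$. There are a tame atlas $(V,W)$ of $Y$ and a lift of $b$ to $V$ such that $W\times_{V^\circ}\Spec\Lambda_b$ is the spectrum of a local ring whose residue field contains $LK_b$.
\end{proposition}

\begin{proof}
Take $O_1,O_2,C,t,u_1,\ldots,u_r$ from Lemma~\ref{region}. Let $n=[L:k(y)]$ and $d=\ell^r$, and choose $q$ and $m$ satisfying \eqref{numbers}.

\smallskip
{\it Step 1: choice of the polynomial.} Write $L=k(y)(\beta)$ with $\beta\neq0$. By separability $L=k(y)(\beta^q)$, so $\beta^q,\beta^{2q},\ldots,\beta^{nq}$ is a basis of $L$. Hence
$$\beta^{md}=\sum_{i=1}^ng_i\beta^{qi}\qquad\text{with }g_i\in k(y).$$
Replacing $\beta$ by $v\beta$, with $v\in k(y)^\times$, multiplies $g_i$ by $v^{md-qi}$, and these exponents are positive. Since $y\in\Spec C$, we may thus assume that the $g_i$ are images of elements of $C$, which we also call $g_i$. Define $F\in C[z]$ by \eqref{poly}, with
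$$\epsilon=t^{N_1},\qquad c_j=u_j^{N_2}.$$
The positive integers $N_1$ and $N_2$ are chosen as follows.

At $b$ we have $|c_j|\leq|t|^{N_2}$. The coefficients of $\Phi-z^{md}$ are integer polynomials in the $c_j$ without constant term, and $\beta$ is a root of $z^{md}-\sum g_iz^{qi}$. So
$$|F(\beta)|\leq\max\bigl(|t|^{N_1},\ |t|^{N_2}\max(1,|\beta|)^{md}\bigr).$$
By Proposition~\ref{stalk} and Lemma~\ref{region}(1), the powers of $|t|$ become smaller than any element of the value group of $LK_b$. So there is $N_0$ such that, whenever $N_1,N_2\geq N_0$, some root of the monic polynomial $F$ is closer to $\beta$ than are the other conjugates of $\beta$ over $K_b$. By Krasner's lemma, the splitting field of $F$ over $K_b$ then contains $LK_b$.

Fix $N_1\geq N_0$. Choose $\kappa\geq N_1$ such that $|g_i|\leq|t|^{-\kappa}$ for all $i$ at every valued point of $O_1$. Then fix $N_2\geq\max(N_0,\kappa\nu)$. Lemma~\ref{estimate}(2) applies, with $\tau=|t|^{-\kappa}$, at every tamely closed valued point of $O_1$.

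Call a tamely closed valued point of the model {\it good} if either it is not a point of $O_1$, or it is a point of $O_1$ and all the roots of $F$ lie in $K$. At a valued point of $O_1\cap O_2$ we have $\max_j|c_j|\geq|t|^{-N_2}\geq\tau^\nu$. By Lemma~\ref{estimate}, if the point is tamely closed, then the roots are separable and none is moved by the Galois group. Therefore {\it every tamely closed valued point of $O_2$ is good.}

\smallskip
{\it Step 2: local covers.} Let $w$ be a boundary point of $O_1$. We construct a neighborhood $V_w$ of $w$ and a torsor $W_w\to V_w^\circ$ under a finite group such that, at each tamely closed valued point of $V_w$, the torsor is split if and only if the point is good.

Let $\alpha_1,\ldots,\alpha_s$ be the distinct roots of $F$ over $K_w$, with multiplicities $e_1,\ldots,e_s$. By Lemma~\ref{estimate}(1), they are nonzero and generate a Galois extension of $K_w$, say with group $\Gamma$. Let $\Lambda'$ be the corresponding finite \'etale local $\Lambda_w$-algebra, and let $a_i\in\Lambda'$ lift $\alpha_i$. By Hensel's lemma there is a unique factorization $F=F_1\cdots F_s$ over $\Lambda'$ into monic polynomials with
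$$F_i\equiv(z-a_i)^{e_i}\pmod{\pp\Lambda'}.$$
The $F_i$ are pairwise comaximal, and $\Gamma$ permutes them faithfully. The $a_i$ are units. Spread out $\Lambda'$, together with all these data, to a $\Gamma$-torsor $W_w\to V_w^\circ$.

Apply Proposition~\ref{stalk}(3) to the elements $a_i^{-1}$ and to the coefficients of $F_i(z+a_i)-z^{e_i}$, and spread out the resulting integral equations. After shrinking $V_w$, we obtain an integer $N\geq0$ with the following property. At every valued point of $V_w$ and every $K^{\sep}$-point of $W_w$ above it, $|a_i|\geq|\pi|^N$, and the coefficients of $F_i(z+a_i)-z^{e_i}$ have absolute value at most $|\pi|^{e_i(N+2\kappa\nu+1)}$. Since $\tau^{-1}\geq|\pi|^{2\kappa}$ by Lemma~\ref{region}(1), each root $a$ of $F_i$ satisfies
$$|a-a_i|\leq|\pi|^{N+2\kappa\nu+1}<\tau^{-\nu}|a_i|.$$
In particular $|a|=|a_i|$, and any two roots $a,a'$ of the same $F_i$ satisfy
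\begin{equation}\label{close}
|a'-a|<\tau^{-\nu}|a|.
\end{equation}

Now take a tamely closed valued point of $V_w$ and a $K^{\sep}$-point of $W_w$ above it. The images of the $F_i$ in $K^{\sep}[z]$ are nonconstant and pairwise coprime, hence distinct. As $\Gamma$ permutes the $F_i$ faithfully, the torsor is split if and only if $\Gal(K^{\sep}/K)$ fixes each of these images. This is certainly the case if the roots of $F$ lie in $K$. Conversely, suppose that each $F_i$ is fixed. If $a$ is a root of $F$ and $\sigma\in\Gal(K^{\sep}/K)$, then $a$ and $\sigma a$ are roots of the same $F_i$. By \eqref{close} and Lemma~\ref{estimate}(2), $\sigma a=a$. So the point is good.

\smallskip
{\it Step 3: the atlas.} By Proposition~\ref{compact}, finitely many $V_w$ cover the boundary of $O_1$ over some model. We include $V_b$ among them. Let $V$ be the disjoint union of these $V_w$ and the pullback of $O_2$. Let $W$ be $W_w$ over $V_w^\circ$, and the trivial cover of degree $1$ over $O_2^\circ$. Then $(V,W)$ is an atlas of $Y$.

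Let $x$ be a tamely closed valued point of the model. By Steps 1 and 2, at any lift of $x$ to $V$ the following are equivalent: $W$ has a $K$-point; $W$ is split; $x$ is good. The last condition does not depend on the lift, so the atlas is tame by $(*)$. Finally, the residue field of $W_b\times_{V_b^\circ}\Spec\Lambda_b$ is the splitting field of $F$ over $K_b$, which contains $LK_b$.
\end{proof}

\begin{theorem}\label{wildsplit}
Every cover is tamely split by some tame atlas of $Y$.
\end{theorem}

\begin{proof}
Let $E\to T$ be a cover over $B$, and let $b$ be a boundary point of $B$ with support $y$. After base change to the strict henselization of $\Lambda_b$, the scheme $T$ is a disjoint union of strictly henselian local schemes, so $E$ splits. That strict henselization is the union of the finite \'etale local $\Lambda_b$-algebras with residue fields $LK_b$, where $L$ ranges over the finite Galois extensions of $k(y)$. So $E$ splits after base change to one of these algebras.

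Apply Proposition~\ref{bump} to the corresponding $L$ and to the boundary point of $\ov Y$ below $b$. We obtain a tame atlas $(V,W)$ and a neighborhood $U$ of $b$ that maps to $V$. By Lemma~\ref{spread}, after shrinking $U$ the cover $E$ splits over $T\times_{B^\circ}W_U$, where $W_U=W\times_{V^\circ}U^\circ$. Consider a tamely closed valued point of $T$ that lifts to $U$ and whose image lifts to $(V,W)$. By $(*)$ it lifts to $T\times_{B^\circ}W_U$, so $E$ splits there. Thus $(V,W)$ tamely splits the cover near $b$, and Lemma~\ref{product}(2) completes the proof.
\end{proof}

\begin{remark}
Adding a polynomial in $z^p$ does not change a derivative. This device for building covers in characteristic $p$ goes back to Abhyankar \cite{Abh}, and was used by Kedlaya \cite{Ked} and Achinger \cite{Ach} to construct finite \'etale maps to affine space. Our polynomial $F$ is allowed to have multiple roots, and the covers $W_w$ record only its clusters of roots. Taking $\Phi$ to be a composite lets us use any number $r$ of parameters while keeping all its local degrees prime to $p$.
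\end{remark}

\section{Compactifications}

We first treat stacks with quasiprojective coarse space.

\begin{theorem}\label{projective}
Let $A$ be a Noetherian ring containing a field, and let $\cX$ be a separated Deligne-Mumford stack of finite type over $A$ whose coarse space is a quasiprojective $A$-scheme. Then $\cX$ has a compactification whose coarse space is projective over $A$.
\end{theorem}

\begin{proof}
Embed the coarse space $Y$ as an open subscheme of a projective $A$-scheme $\ov Y$. After a blowup, its complement is an effective Cartier divisor. By Lemma~\ref{exists}, $\cX$ has an atlas. In characteristic $0$ this atlas is tame. In characteristic $p$, Theorem~\ref{wildsplit} gives a tame atlas of $Y$ that tamely splits its transition cover, and the product is a tame atlas of $\cX$ by Lemma~\ref{product}(1).

By Proposition~\ref{kummer}, the transition cover of a tame atlas of $\cX$ is split by an unramified atlas of $Y$. A second application of Lemma~\ref{product}(1) yields an unramified atlas of $\cX$. Theorem~\ref{glue} now gives a compactification that is proper and quasifinite over a model. Its coarse space is finite over that model, hence projective over $A$.
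\end{proof}

For the general case we use three results on Noetherian algebraic spaces.
\begin{itemize}
\item[(a)] A separated algebraic space of finite type over $S$ is open in a proper one \cite[Theorem 1.2.1]{CLO}.
\item[(b)] A proper morphism $Q\to O$ that is an isomorphism over an open subspace $Y$ is dominated by a blowup of $O$ with center disjoint from $Y$; see \cite[\S5.7]{RG} or \cite{Stacks}.
\item[(c)] If $Z$ is a nonempty reduced closed subspace of $N$, then there is an \'etale map $\varphi:P\to N$, with $P$ an affine scheme, such that $\varphi^{-1}(Z)$ is nonempty and maps isomorphically onto an open subspace of $Z$. This follows from the stratification in \cite[Proposition 5.7.6]{RG}.
\end{itemize}

\begin{theorem}\label{main}
Let $S$ be a Noetherian algebraic space over a field. Every Deligne-Mumford stack that is separated and of finite type over $S$ is an open substack of a Deligne-Mumford stack that is proper over $S$.
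\end{theorem}

\begin{proof}
Let $Y$ be the coarse space of the given stack $\cX$. By (a), $Y$ is open in an algebraic space $N$ that is proper over $S$. Consider the open subspaces $O$ of $N$ containing $Y$ over which there is a proper Deligne-Mumford stack whose restriction to $Y$ is $\cX$. One such subspace is $Y$. Choose a maximal one, $O$, with corresponding stack $\cX_1$. It suffices to show that $O=N$.

Suppose not. The coarse space $Q$ of $\cX_1$ is proper over $O$, and $Q\to O$ is an isomorphism over $Y$. By (b), there is a blowup $O'\to O$, with center disjoint from $Y$, that factors through $Q$. Replace $\cX_1$ by $\cX_1\times_QO'$. The new stack is still proper over $O$ and still restricts to $\cX$. Its coarse space is finite over $O'$.

Apply (c) to $Z=N\smallsetminus O$, and put $O_P=\varphi^{-1}(O)$ and $\cX_P=\cX_1\times_OO_P$. The coarse space of $\cX_P$ is finite over a blowup of $O_P$, so it is quasiprojective over the affine scheme $P$. By Theorem~\ref{projective}, $\cX_P$ is open in a Deligne-Mumford stack $\cX_2$ that is proper over $P$. We may assume that it is dense. Since $\cX_P$ is proper over $O_P$, it is also closed in $\cX_2\times_PO_P$, and hence equal to it.

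By the choice of $\varphi$, the space $P\times_NP$ is the union of two open subspaces, the diagonal and $O_P\times_OO_P$. So $\cX_1$, $\cX_2$ and their identification over $O_P$ define a descent datum for the \'etale covering of $O\cup\varphi(P)$ by $O$ and $P$. (This is the gluing along an \'etale neighborhood studied in \cite{RydDev}.) The descended stack is Deligne-Mumford and proper over $O\cup\varphi(P)$, since both properties are \'etale local on the base. Its restriction to $Y$ is $\cX$. This contradicts the maximality of $O$.
\end{proof}

\begin{corollary}
Let $f:\cX\to\cY$ be an $S$-morphism of Deligne-Mumford stacks that are separated and of finite type over $S$. Then $f$ is the composite of an open immersion and a proper morphism of Deligne-Mumford stacks.
\end{corollary}

\begin{proof}
Let $\ov\cX$ be a compactification of $\cX$. The graph $\cX\to\cX\times_S\cY$ is finite, because $\cY$ is separated. So $\cX\to\ov\cX\times_S\cY$ is representable, quasifinite and separated. By Zariski's main theorem \cite[Th\'eor\`eme 16.5]{LMB}, it is an open immersion followed by a finite morphism. The projection $\ov\cX\times_S\cY\to\cY$ is proper.
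\end{proof}

We close with a small example to which the theorem applies, and which is neither tame nor the quotient of an algebraic space by a finite group.

\begin{example}
Let $k$ be an algebraically closed field of characteristic $p$, and let $Y$ be the complement of the origin in $\Spec k[x,y]$. The Artin-Schreier sequence sends the class of $1/(xy)$ in $H^1(Y,\OO_Y)$ to a class in $H^2(Y,\mathbb Z/p)$. Let $\cX\to Y$ be the corresponding gerbe, a smooth separated Deligne-Mumford stack with stabilizers of order $p$.

A finite \'etale cover of $\cX$ by an algebraic space would be finite and \'etale over $Y$. By purity it would split over the punctured spectrum $Y'$ of the strict henselization at the origin. The gerbe would then be trivial over $Y'$, so $1/(xy)$ would have the form $u^p-u$ in
$$H^1(Y',\OO_{Y'})=\bigoplus_{i,j>0}k\,x^{-i}y^{-j}.$$
This is impossible, because for $u\neq0$ the component of lowest degree of $u^p-u$ is a $p$th power. Nevertheless, by Theorem~\ref{projective}, $\cX$ is open in a proper Deligne-Mumford stack with projective coarse space.
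\end{example}

\end{document}
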